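\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remk}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}

\title[Forward-backward equations with an arbitrary coercive flux]{Weak solutions for forward-backward parabolic equations with an arbitrary coercive flux, convection and reaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that scalar diffusion equations whose flux is continuous, coercive and of standard growth have weak solutions in every dimension and for every square integrable initial datum. The flux need not be monotone, symmetric or a gradient. Convection and reaction are allowed under a one-sided Lipschitz condition. There is either one weak solution or a continuum of them, and we give the exact criterion. For one-dimensional fluxes with two forward phases, we also remove the relation between the convection and reaction coefficients from a theorem of Kim and Yan on Lipschitz forward solutions, and we construct forward solutions for arbitrary lower-order terms of linear growth.
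\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the solvability of the scalar diffusion equation
\begin{equation}\label{eq}
u_t=\dv\sigma(Du)+b(x,t)\cdot Du+g(x,t,u)\quad\mbox{in $\Omega_T=\Omega\times(0,T)$}
\end{equation}
under the initial and boundary conditions
\begin{equation}\label{ib}
\begin{cases}
u=u_0&\mbox{on $\Omega\times\{t=0\}$},\\
u=0\quad\mbox{or}\quad\sigma(Du)\cdot\mathbf n=0&\mbox{on $\partial\Omega\times(0,T)$}.
\end{cases}
\end{equation}
Here $\Omega\subset\R^n$, $n\ge1$, is a bounded Lipschitz domain with outer normal $\mathbf n$, $T>0$, and $u_0\in L^2(\Omega)$.

Of the flux we ask only that, for some $1<m<\infty$ and $\lambda,\Lambda>0$,
\begin{equation}\label{flux}
\sigma\in C(\R^n;\R^n),\quad \sigma(p)\cdot p\ge\lambda|p|^m-\Lambda,\quad|\sigma(p)|\le\Lambda(1+|p|^{m-1}).
\end{equation}
These are the usual hypotheses of monotone operator theory, with monotonicity deleted.

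Let $W=W^{1,m}_0(\Omega)\cap L^2(\Omega)$ for the Dirichlet problem and $W=W^{1,m}(\Omega)\cap L^2(\Omega)$ for the Neumann problem. Let $m'=m/(m-1)$. We assume that $b\in L^\infty(\Omega_T;\R^n)$, with $b=0$ if $m<2$, that $g$ is a Carath\'eodory function, and that
\begin{equation}\label{lower}
\begin{cases}
\int_\Omega(b(\cdot,t)\cdot Dv)\,v\,dx\le L\int_\Omega v^2dx\quad\mbox{for all $v\in W$ and a.e. $t$},\\
(g(x,t,s)-g(x,t,s'))(s-s')\le L|s-s'|^2,\\
|g(x,t,s)|\le L|s|+f(x,t)
\end{cases}
\end{equation}
for some $L\ge0$ and $f\in L^{m'}(0,T;L^2(\Omega))$. The first line holds if $b$ is uniformly Lipschitz in $x$ and, in the Neumann case, $b\cdot\mathbf n\le0$.

Nonmonotone fluxes occur in models of phase transitions and population dynamics, and in gradient flows of nonconvex energies. Approximation schemes for such flows lead to Young measure solutions \cite{De,KP,Sl}. Exact weak solutions have been constructed under assumptions on the shape of $\sigma$. In one dimension this began with H\"ollig \cite{Ho} and Zhang \cite{Zh,Zh1}; see also \cite{CKK,KYn}. Kim and Yan \cite{KY15,KY18,KY17} treated smooth data in all dimensions for radial fluxes with several specific types of profile. The results of Yan \cite{Ya} and of Guo, Kim and Yan \cite{GKY} apply to nonradial fluxes and even to systems. They require an open family of configurations on the graph of $\sigma$, and special data admitting a $C^1$ subsolution in the associated open set.

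Our starting point is the paper \cite{KY} of Kim and Yan. For $n=1$, a flux with two forward phases, smooth data and $g=cu+f$, it produces Lipschitz solutions whose spatial derivative avoids the backward phase, provided that $c-b_x$ depends only on $t$.

We show that \eqref{flux} and \eqref{lower} alone guarantee a weak solution, and we determine exactly when it is unique. To our knowledge, existence in this generality is new even when $\sigma$ is a gradient and $b=g=0$. In the setting of \cite{KY}, we show in addition that the conclusions of that paper hold for all H\"older continuous $b$ and $c$, and that forward solutions exist for every lower-order term of linear growth. Our general theorem gives solutions in the energy class; we do not prove that they are Lipschitz. We can dispense with the one-sided bounds in \eqref{lower} only in the setting of \cite{KY}. Noncoercive fluxes, such as that of Perona and Malik, are not covered.

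The works above keep their oscillations inside an open set of admissible states. Under \eqref{flux} no such set need exist. We instead correct each oscillating approximation by solving a monotone problem. This is possible because every monotone subset of the lamination hull of the graph of $\sigma$ extends to a maximal monotone graph \emph{inside the hull}. That statement is in the spirit of the extension theorem of Debrunner and Flor \cite{DF}. Baire's method, the use of continuity points of the gradient and the localization of hulls are borrowed from the theory of differential inclusions \cite{DM,Ki}. The localized plane waves are essentially those of \cite{GKY,KY15}, and the identification of the flux is modeled on Minty's trick.

Section \ref{s:main} states the results. Section \ref{s:sub} constructs subsolutions. Section \ref{s:adm} formulates the key lemma, from which Section \ref{s:proof} deduces the general theorem. The key lemma is proved in Section \ref{s:key}, after two technical lemmas in Section \ref{s:tech}. Section \ref{s:1d} treats the one-dimensional results.

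We end with some notation. Points of $\R^{2n}$ are written $w=(p,\beta)$, and $p_w$ denotes the first component of $w$. We put
\[
Q(w)=p\cdot\beta,\qquad G_z(w)=-Q(w-z),\qquad\kappa(p)=(p,\sigma(p)).
\]
The fibers of $F\subset\R^{2n}$ are the sets $F(p)=\{\beta\,|\,(p,\beta)\in F\}$. A set $S$ is \emph{monotone} if $Q(w-w')\ge0$ for all $w,w'\in S$. A function is \emph{simple} if it takes finitely many values, each on a measurable set. We write $\cY=C([0,T];L^2(\Omega))$ and $\LL=L^m(\Omega_T;\R^n)\times L^{m'}(\Omega_T;\R^n)$. Finally, $\cB u=b\cdot Du+g(x,t,u)$ and $s_+=\max\{s,0\}$.

\section{Main results}\label{s:main}

\begin{defn}
Let $u\in L^m(0,T;W)\cap\cY$ with $u_t\in L^{m'}(0,T;W^*)$, and let $V\in L^{m'}(\Omega_T;\R^n)$. The pair $(u,V)$ is \emph{balanced} if $u(0)=u_0$ and
\begin{equation}\label{bal}
\langle u_t,v\rangle+\int_\Omega V\cdot Dv\,dx=\int_\Omega(\cB u)\,v\,dx\quad\mbox{for all $v\in W$ and a.e. $t$}.
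\end{equation}
We call $u$ a \emph{weak solution} of \eqref{eq}--\eqref{ib} if $(u,\sigma(Du))$ is balanced.
\end{defn}

Uniqueness is governed by the set
\[
\cR=\{p\in\R^n\,|\,(\sigma(q)-\sigma(p))\cdot(q-p)\ge0\mbox{ for all }q\in\R^n\}.
\]
The short form of our main result is the following.

\begin{thm}\label{t:simple}
Assume \eqref{flux} and \eqref{lower}. For every $u_0\in L^2(\Omega)$, problem \eqref{eq}--\eqref{ib} has a weak solution. If some weak solution satisfies $Du\in\cR$ a.e.\ in $\Omega_T$, then it is the only one. Otherwise there is a continuum of weak solutions.
\end{thm}

\begin{remk}
The backward heat equation shows that coercivity cannot be dropped. Neither can continuity. Take $n=1$, $\sigma(s)=s+\operatorname{sgn}s$, $u_0=0$, $b=0$ and $g=-V'(x)$, where $0\not\equiv V\in C_c^\infty(\Omega)$ and $|V|\le1$. Testing with $u$ forces $u=0$, which is not a solution.
\end{remk}

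\subsection{Differential inclusion and subsolutions}
Weak solutions correspond to balanced pairs with $(Du,V)\in K$ a.e., where $K=\kappa(\R^n)$ is the graph of $\sigma$. A segment $[w,w']$ is \emph{null} if $Q(w-w')=0$. A set is \emph{lamination convex} if it contains every null segment whose endpoints it contains. Let
\[
H=\mbox{the smallest closed lamination convex set containing $K$}.
\]
A \emph{subsolution} is a balanced pair with $(Du,V)\in H$ a.e. Let $\cA$ be the set of first components of subsolutions, and let $\cX$ be its closure in $\cY$. Every weak solution lies in $\cA$.

\begin{thm}\label{t:detail}
Assume \eqref{flux} and \eqref{lower}, and let $u_0\in L^2(\Omega)$.
\begin{itemize}
\item[(a)] $\cX$ is nonempty.
\item[(b)] The set of weak solutions contains a dense $G_\delta$ subset of $\cX$.
\item[(c)] If a weak solution $u$ satisfies $Du\in\cR$ a.e., then $\cX=\{u\}$. If there is no such solution, then $\cX$ has no isolated points.
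\end{itemize}
\end{thm}

Theorem \ref{t:simple} follows, since a dense $G_\delta$ subset of a nonempty separable complete metric space without isolated points has the cardinality of the continuum.

\begin{remk}
Suppose $\sigma=D\Phi$, and let $\Phi^{**}$ be the convex envelope of $\Phi$. Each $p$ is a convex combination of points $p_i$ with $D\Phi(p_i)=D\Phi^{**}(p)$, so the graph of $D\Phi^{**}$ lies in $H$. By (b), the solution of the convexified problem is a limit in $\cY$ of exact weak solutions.
\end{remk}

\subsection{Two-phase forward solutions in one dimension}
Now let $\Omega=(0,1)$. In place of \eqref{flux} and \eqref{lower}, assume as in \cite{KY} that, for some $0<s_1<s_2$ and $0<\alpha<1$,
\begin{equation}\label{two}
\begin{cases}
\sigma\in C^{1+\alpha}(\R\setminus(s_1,s_2)),\quad\sigma'>0\mbox{ outside }[s_1,s_2],\\
\lambda\le\sigma'\le\Lambda\mbox{ outside }[s_1/2,2s_2],\quad\sigma(0)=0\le\sigma(s_2)<\sigma(s_1).
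\end{cases}
\end{equation}
A solution is \emph{forward} if $u_x\notin[s_1,s_2]$ a.e. Fix $\sigma(s_2)<r_1<r_2<\sigma(s_1)$. For $r\in[r_1,r_2]$, define $s_r^-<s_1$ and $s_r^+>s_2$ by $\sigma(s_r^\pm)=r$. Put
\[
U=\{(s,r)\,|\,r_1<r<r_2,\ s_r^-<s<s_r^+\}.
\]
Following \cite[Section 3]{KY}, choose $\tilde\sigma\in C^{1+\alpha}(\R)$ with $\tilde\sigma'$ between two positive constants, such that $\tilde\sigma=\sigma$ outside $(s^-_{r_1},s^+_{r_2})$ and the graph of $\tilde\sigma$ over this interval lies in $U$.

Let $b,c,f\in C^{\alpha,\alpha/2}(\bar\Omega_T)$, and let $u_0\in C^{2+\alpha}(\bar\Omega)$ with $u_0'(0)=u_0'(1)=0$. Consider
\begin{equation}\label{lin}
u_t=(\sigma(u_x))_x+bu_x+cu+f,\qquad u(\cdot,0)=u_0,\qquad u_x|_{\partial\Omega}=0.
\end{equation}
With $\tilde\sigma$ in place of $\sigma$, this problem has a solution $u^*\in C^{2,1}(\bar\Omega_T)$; see \cite[Theorem 13.24]{Ln}. No derivative of $b$ is needed here: the H\"older estimate for $v=u_x^*$ comes from the equation $v_t=(\tilde\sigma'(v)v_x+bv+cu^*+f)_x$. Set
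\[
V^*=\tilde\sigma(u_x^*),\qquad E^*=\{(x,t)\in\Omega_T\,|\,s^-_{r_1}<u^*_x<s^+_{r_2}\}.
\]
If $E^*=\emptyset$, then $u^*$ is already a forward solution of \eqref{lin}. Otherwise the transition gauge of \cite{KY} is defined by
\[
\Gamma(u,V)=\frac1{|E^*|}\int_{E^*}\frac{u_x-s_V^-}{s_V^+-s_V^-}\,dxdt,
\]
and $0<\Gamma(u^*,V^*)<1$.

\begin{thm}\label{t:lip}
Assume \eqref{two} and $E^*\ne\emptyset$. For every $\epsilon>0$, problem \eqref{lin} has a continuum of Lipschitz forward solutions $u$ such that
\begin{itemize}
\item[(a)] $u=u^*$ outside $E^*$, and $u_x\in[s^-_{r_1},s^-_{r_2}]\cup[s^+_{r_1},s^+_{r_2}]$ a.e.\ in $E^*$;
\item[(b)] $\sigma(u_x)$ agrees a.e.\ with a continuous function $V$;
\item[(c)] $|u-u^*|$, $|u_t-u_t^*|$ and $|V-V^*|$ are at most $\epsilon$ a.e.;
\item[(d)] the fraction of $E^*$ where $u_x>s_2$ is within $\epsilon$ of $\Gamma(u^*,V^*)$.
\end{itemize}
\end{thm}

This is the main theorem of \cite{KY} without its hypotheses $b\in C^{1,0}$ and $c=b_x+d(t)$. If Lipschitz regularity is not required, the lower-order term can be arbitrary.

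\begin{thm}\label{t:rough}
Assume \eqref{two}. Let $\mathcal G$ be a Carath\'eodory function with $|\mathcal G(x,t,s,p)|\le L(|s|+|p|)+f(x,t)$, where $f\in L^2(\Omega_T)$. For every $u_0\in H^1(0,1)$ there is $u\in H^1(\Omega_T)$ such that $u(\cdot,0)=u_0$, $\sigma(u_x)\in L^2(0,T;H^1_0(0,1))$, and
\[
u_t=(\sigma(u_x))_x+\mathcal G(x,t,u,u_x),\qquad u_x\notin[s_1,s_2]\qquad\mbox{a.e.\ in $\Omega_T$}.
\]
\end{thm}

\section{Construction of subsolutions by monotone problems}\label{s:sub}

Conditions \eqref{flux} and \eqref{lower} are in force until the end of Section \ref{s:key}.

\subsection{Bounds on the hull}
We often use the fact that $Q(\cdot-z)$ is affine on every null segment. By \eqref{flux}, there are $\lambda_0,\Lambda_0>0$ such that
\begin{equation}\label{coer}
\lambda_0(|p|^m+|\beta|^{m'})-p\cdot\beta\le\Lambda_0
\end{equation}
on $K$. The left side is convex on null segments, so \eqref{coer} holds on $H$. Consequently,
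\begin{gather}
|\beta|\le C(1+|p|^{m-1})\quad\mbox{for $(p,\beta)\in H$},\label{growth}\\
|w|\le C(R)\quad\mbox{whenever $w\in H$, $|z|\le R$ and $G_z(w)\ge0$}.\label{bdd}
\end{gather}

\subsection{Monotone graphs in the hull}
Call $F\subset H$ \emph{full} if it is closed and lamination convex and all its fibers are nonempty. Thus $H$ is full. The fibers of a full set are compact and convex. By closedness and \eqref{growth}, they depend upper semicontinuously on $p$. For $S\subset F$, put
\[
F_S=\{w\in F\,|\,Q(w-k)\ge0\mbox{ for all }k\in S\}.
\]

\begin{lem}\label{l:full}
Let $F$ be full.
\begin{itemize}
\item[(a)] Given $q\in\R^n$, $e\in\R^n\setminus\{0\}$ and $r\in\R$, there is $s\in\R$ with $r\in e\cdot F(q+se)$. If $e\cdot F(q)\subset(-\infty,r)$, one can take $s>0$.
\item[(b)] If $S\subset F$ is monotone, then $F_S$ is full.
\end{itemize}
\end{lem}

\begin{proof}
(a) For $\beta\in F(q+se)$, \eqref{coer} and Young's inequality give
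\[
s\,e\cdot\beta\ge\lambda_0|q+se|^m-C(q).
\]
Hence the compact interval $e\cdot F(q+se)$ tends to $\pm\infty$ as $s\to\pm\infty$. The sets of $s$ for which it lies strictly below $r$ and strictly above $r$ are open and disjoint. Both assertions follow by connectedness.

(b) The set $F_S$ is closed and lamination convex. First let $S=\{k\}$, where $k=(p_0,\beta_0)$, and suppose that $F_S(q)=\emptyset$. Then $e=q-p_0\ne0$ and $e\cdot F(q)\subset(-\infty,e\cdot\beta_0)$. By (a), $F$ contains a point $w=(q+se,\beta)$ with $s>0$ and $e\cdot\beta=e\cdot\beta_0$. The segment $[k,w]$ is null, lies in $F_S$ and passes over $q$. This is a contradiction.

Finite sets $S$ are handled by induction, since each new point of $S$ belongs to the full set cut out by the preceding ones. The general case follows from the compactness of the fibers.
\end{proof}

Let $\cM$ be the family of all full monotone subsets of $H$.

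\begin{pro}\label{p:ext}
Every monotone subset of $H$ is contained in some $M\in\cM$. Every $M\in\cM$ is maximal monotone in $\R^{2n}$.
\end{pro}

\begin{proof}
By Zorn's lemma, the given set lies in a set $M$ that is maximal among monotone subsets of $H$. Then $M=H_M$, which is full by Lemma \ref{l:full}.

Let $M\in\cM$ and $\beta\notin M(p)$. There is $e$ with $e\cdot M(p)<e\cdot\beta$. For small $s>0$ we still have $e\cdot M(p+se)<e\cdot\beta$. So $M\cup\{(p,\beta)\}$ is not monotone.
\end{proof}

\subsection{Modified problems}
Suppose that $(u,V)$ is balanced and that $(Du,V)$ satisfies an inequality of the form \eqref{coer} a.e. Testing \eqref{bal} with $u$ and using Gronwall's lemma gives
\begin{equation}\label{apriori}
\|u\|_{\cY}+\|(Du,V)\|_{\LL}+\|\cB u\|_{L^{m'}(0,T;L^2)}\le C.
\end{equation}
In particular, all subsolutions obey one such bound. If balanced pairs satisfy \eqref{apriori}, $u_j\to u$ in $\cY$ and $V_j\rightharpoonup V$, then $\cB u_j\rightharpoonup\cB u$, and so $(u,V)$ is balanced.

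We use the following classical theorem; see \cite[Chapter 2]{Li} and \cite[Chapter 8]{Ro}. \emph{If $a(x,t,p)$ is Carath\'eodory, monotone in $p$, and satisfies the inequalities in \eqref{flux} uniformly in $(x,t)$, then there is $u$ such that $(u,a(x,t,Du))$ is balanced.} Indeed, the substitution $u=e^{2Lt}\tilde u$ makes the whole operator monotone. Versions for graphs are also known (compare \cite{BMM}), and we derive the one we need.

\begin{pro}\label{p:solve}
For every simple $M\colon\Omega_T\to\cM$, there is a subsolution with $(Du,V)\in M(x,t)$ a.e.
\end{pro}

\begin{proof}
Let $a(x,t,p)$ be the element of least norm in the fiber of $M(x,t)$ over $p$. Let $a_\epsilon$, $0<\epsilon<1$, be its mollification in $p$. These functions are monotone and satisfy \eqref{flux} with constants independent of $\epsilon$. By monotonicity of $M$ and \eqref{growth},
\begin{align}
(a_\epsilon(p)-a_{\epsilon'}(q))\cdot(p-q)&\ge-C(\epsilon+\epsilon')(1+|p|+|q|)^{m-1},\label{mol1}\\
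(a_\epsilon(p)-\gamma)\cdot(p-q)&\ge-C\epsilon(1+|p|+|q|)^{m-1}\quad\mbox{for $(q,\gamma)\in M$}.\label{mol2}
\end{align}
Let $(u_\epsilon,V_\epsilon)$ be balanced, with $V_\epsilon=a_\epsilon(x,t,Du_\epsilon)$. By \eqref{apriori}, \eqref{mol1} and Gronwall's lemma, $u_\epsilon$ converges in $\cY$ to some $u$. Along a sequence, $V_\epsilon\rightharpoonup V$, and $(u,V)$ is balanced. The energy identities give $\int V_\epsilon\cdot Du_\epsilon\to\int V\cdot Du$.

Put $w=(Du,V)$. Then \eqref{mol2} yields $\int_{\Omega_T}Q(w-k)\ge0$ for every $k\in\LL$ with $k\in M$ a.e. Let $B$ be a measurable set on which $M$ has a constant value $M_0$. Take $k=k_0\in M_0$ on $B$ and $k=(Du,a(x,t,Du))$ elsewhere. This gives $\int_BQ(w-k_0)\ge0$. Now vary $B$, and let $k_0$ range over a countable dense subset of $M_0$. Maximality shows that $w\in M$ a.e.
\end{proof}

Propositions \ref{p:ext} and \ref{p:solve} prove Theorem \ref{t:detail}(a).

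\section{Admissible set and key lemma}\label{s:adm}

\subsection{Correction of approximate subsolutions}
A \emph{test pair} in an open set $O\subset\R^{n+1}$ is a function $(\varphi,\Psi)\in C_c^\infty(O;\R\times\R^n)$ with $\varphi_t=\dv\Psi$.

\begin{lem}\label{l:corr}
Let $(u,V)$ and $(u',V')$ be subsolutions, and put $w=(Du,V)$, $w'=(Du',V')$. Let $(\varphi,\Psi)$ be a test pair in $\Omega_T$, and let $\|k\|_{\LL}\le R$. Assume that $Q(w'-k)\ge0$ a.e.\ and that
\[
\delta:=\|\varphi\|_\infty+\|w+(D\varphi,\Psi)-k\|_{\LL}\le1.
\]
Then, with $C$ depending only on $R$ and the data,
\[
\|u'-u\|_{\cY}^2+\int_{\Omega_T}Q(w'-k)\le C\delta.
\]
\end{lem}

\begin{proof}
Test the equation for $v=u'-u-\varphi$ with $v$:
\[
\tfrac12\|v(t)\|_{L^2}^2+\int_0^t\!\!\int_\Omega Q\big(w'-w-(D\varphi,\Psi)\big)=\int_0^t\!\!\int_\Omega(\cB u'-\cB u)\,v.
\]
By \eqref{apriori} and H\"older's inequality, replacing the argument of $Q$ by $w'-k$ changes the left side by at most $C\delta$. By \eqref{lower} and \eqref{apriori}, the right side is at most
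\[
2L\int_0^t\|u'-u\|_{L^2}^2+C\delta\le4L\int_0^t\|v\|_{L^2}^2+C'\delta.
\]
Gronwall's lemma finishes the proof.
\end{proof}

\subsection{Admissible fluxes}
We call $u\in\cX$ \emph{stable} if $Du_j\to Du$ strongly in $L^m$ whenever $u_j\to u$ in $\cX$. Put
\[
\cV(u)=\{V\,|\,(u,V)\mbox{ is a subsolution}\}.
\]

\begin{lem}\label{l:closed}
Let $u$ be stable. If $(u_j,V_j)$ are subsolutions, $u_j\to u$ in $\cY$ and $V_j\rightharpoonup V$, then $V\in\cV(u)$. The set $\cV(u)$ is nonempty, convex and weakly compact in $L^{m'}$.
\end{lem}

\begin{proof}
The pair $(u,V)$ is balanced. Along a subsequence, $Du_j\to Du$ a.e. Upper semicontinuity gives $\operatorname{dist}(V_j,H(Du))\to0$ a.e. The fibers are convex, so Mazur's lemma gives $V\in H(Du)$ a.e. Nonemptiness and weak compactness now follow from \eqref{apriori}. Convexity follows from that of the fibers.
\end{proof}

\subsection{Key lemma}
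The main step is the following statement, proved in Section \ref{s:key}.

\begin{lem}[\bf Key Lemma]\label{l:key}
Let $u$ be stable, $R_0>0$ and $E=\{|Du|\le R_0\}$. Let $\xi\colon\Omega_T\to\R^n$ be measurable with $|\xi|\le1$. For every $\delta>0$, there is $V\in\cV(u)$ with
\[
\xi\cdot(V-\sigma(Du))\le\delta\quad\mbox{a.e.\ in $E$}.
\]
\end{lem}

\section{Proof of Theorem \ref{t:detail}}\label{s:proof}

\subsection{Baire's category method}
The function $u\mapsto\|Du\|_{L^m}$ is bounded and lower semicontinuous on the complete metric space $\cX$. Its points of continuity therefore form a dense $G_\delta$ set. Convergence in $\cX$ implies weak convergence of the gradients, and $L^m$ is uniformly convex. Hence all these points are stable, and part (b) follows from the next proposition.

\begin{pro}\label{p:stable}
Every stable $u\in\cX$ is a weak solution.
\end{pro}

\begin{proof}
Suppose $\sigma(Du)\notin\cV(u)$. By Lemma \ref{l:closed} and the Hahn--Banach theorem, there is $\xi\in L^m(\Omega_T;\R^n)$ with
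\[
\inf_{V\in\cV(u)}\int_{\Omega_T}\xi\cdot(V-\sigma(Du))>0.
\]
Since $\cV(u)$ is bounded, we may truncate and rescale $\xi$ so that $|\xi|\le1$ and $\xi=0$ on $\{|Du|>R_0\}$ for some $R_0$. This contradicts Lemma \ref{l:key}.
\end{proof}

\subsection{Completion of the proof}
It remains to prove (c). Let $u$ be a weak solution with $Du\in\cR$ a.e. Every weak solution $u'$ satisfies $Q(\kappa(Du')-\kappa(Du))\ge0$, so Lemma \ref{l:corr} with $\delta=0$ gives $u'=u$. By (b), $\cX=\{u\}$.

Conversely, let $u$ be isolated in $\cX$. Then $u$ is stable and hence a weak solution. We show that $Du\in\cR$ a.e. Fix $e\in\R^n$, a compact set $B_0\subset\Omega_T$, and $\zeta\in C_c^\infty(\Omega_T)$ with $D\zeta=e$ on $B_0$. For measurable $B\subset B_0$ and $0<\epsilon<1$, put
\[
s=\mathbf 1_B+\epsilon\mathbf 1_{\Omega_T\setminus B},\qquad k=\kappa(Du+sD\zeta).
\]
Then $k\to\kappa(Du)$ in $\LL$ as $|B|+\epsilon\to0$.

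Choose simple $K$-valued functions $k_j\to k$ in $\LL$. Propositions \ref{p:ext} and \ref{p:solve} provide subsolutions $(u_j,V_j)$ with $Q((Du_j,V_j)-k_j)\ge0$ a.e. If $|B|+\epsilon$ is small enough, Lemma \ref{l:corr} and the isolation of $u$ force $u_j=u$ for large $j$. A weak limit point $V\in\cV(u)$ of $(V_j)$ then satisfies $Q((Du,V)-k)\ge0$. As $s>0$, this means
\[
D\zeta\cdot\big(\sigma(Du+sD\zeta)-V\big)\ge0\quad\mbox{a.e.}
\]
Both $(u,V)$ and $(u,\sigma(Du))$ are balanced, so $\int D\zeta\cdot V=\int D\zeta\cdot\sigma(Du)$. Integrating and letting $\epsilon\to0$, we obtain
\[
\int_Be\cdot\big(\sigma(Du+e)-\sigma(Du)\big)\ge0
\]
for all $B\subset B_0$ of small measure. Thus the integrand is nonnegative a.e.\ in $B_0$, and hence in $\Omega_T$. Letting $e$ range over $\mathbb Q^n$ gives $Du\in\cR$ a.e. This proves Theorem \ref{t:detail}, subject to Lemma \ref{l:key}.

\section{Two technical lemmas}\label{s:tech}

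The first lemma splits a point of $H$ until it reaches either $K$ or the zero set of $G_z$. For $z\in\R^{2n}$, put
\[
S_z=\{k\in K\,|\,G_z(k)\ge0\}\cup\{k\in H\,|\,G_z(k)=0\}.
\]
This set is bounded by \eqref{bdd}. Let $\bar m=\max\{m,m'\}\ge2$.

\begin{lem}\label{l:osc}
Let $w\in H$ with $G_z(w)\ge0$. For every bounded open $O\subset\R^{n+1}$ and $\delta>0$, there are a test pair $(\varphi,\Psi)$ in $O$ and a simple function $k\colon O\to S_z$ such that
\begin{gather}
\|\varphi\|_\infty+\|w+(D\varphi,\Psi)-k\|_{L^{\bar m}(O)}<\delta,\label{osc1}\\
\Big|\int_O\big(G_z(k)-G_z(w)\big)\Big|<\delta.\label{osc2}
\end{gather}
\end{lem}

\begin{proof}
Every test pair satisfies
\[
\int D\varphi=0,\qquad\int\Psi=-\int x\varphi_t=0,\qquad\int D\varphi\cdot\Psi=-\int\varphi\varphi_t=0.
\]
Hence $\int_OG_z(w+(D\varphi,\Psi))=|O|G_z(w)$. So \eqref{osc2} follows from \eqref{osc1} with a smaller $\delta$.

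Let $Z$ be the set of $w\in H$ with $G_z(w)\ge0$ for which \eqref{osc1} can be achieved for all $O$ and $\delta$. It is closed and contains $S_z$. To see that it is lamination convex, let
\[
w=\theta w_1+(1-\theta)w_2,\qquad w_1,w_2\in Z,\qquad w_1-w_2=(e,\gamma),
\]
where $e\cdot\gamma=0$ and $0<\theta<1$. Let $h_0$ be the $1$-periodic function equal to $1-\theta$ on $(0,\theta)$ and to $-\theta$ on $(\theta,1)$. Let $h$ be smooth and periodic, with $h''$ a mollification of $h_0$. Let $\chi\in C_c^\infty(O;[0,1])$.

If $e\ne0$, put $y=e\cdot x$, $\psi=\epsilon^2|e|^{-2}\chi\,h(y/\epsilon)$ and
\[
\varphi=e\cdot D\psi,\qquad\Psi=\psi_te+|e|^{-2}\big((e\cdot D\varphi)\gamma-(\gamma\cdot D\varphi)e\big).
\]
If $e=0$, put $y=t$, $\psi=\epsilon\chi\,h'(y/\epsilon)$, $\varphi=\gamma\cdot D\psi$ and $\Psi=\psi_t\gamma$. In both cases $(\varphi,\Psi)$ is a test pair, and
\[
|\varphi|+\big|(D\varphi,\Psi)-\chi\,h''(y/\epsilon)(e,\gamma)\big|\le C\epsilon.
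\]
Choose first $\chi$ and $h$, and then $\epsilon$. In this way $\varphi$ becomes arbitrarily small and $w+(D\varphi,\Psi)$ becomes arbitrarily close in $L^{\bar m}(O)$ to $w+h_0(y/\epsilon)(e,\gamma)$. The latter function equals $w_1$ and $w_2$ on two disjoint open sets $O_1$ and $O_2$ that fill $O$ up to a null set. Adding the test pairs for $w_i$ in $O_i$ shows that $w\in Z$.

Let $Z'=\{w\in H\,|\,G_z(w)\le0\}$, which is also closed and lamination convex. A null segment from $Z$ to $Z'$ lies in $H$ and contains a zero of $G_z$. That point belongs to $Z\cap Z'$. Therefore $Z\cup Z'$ is lamination convex. It is closed and contains $K$, so it equals $H$. Thus $Z=\{w\in H\,|\,G_z(w)\ge0\}$.
\end{proof}

Lemma \ref{l:corr} controls only $Q(w'-k)$. The corrected state $w'$ may therefore slide away from $k$ along a null segment. The second lemma provides a graph on which such sliding can only decrease the positive part of $G_z$.

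\begin{lem}\label{l:tilt}
For every $R>0$ there are $c_0,C>0$ with the following property. If $k,z\in H$ and $|k|,|z|\le R$, then there is $M(k,z)\in\cM$ containing $k$ such that
\begin{equation}\label{tilt}
G_z(w)_+\le\exp(-c_0|p_w-p_k|)\,G_z(k)_++C\sqrt{Q(w-k)}
\end{equation}
for all $w\in M(k,z)$.
\end{lem}

\begin{proof}
If $G_z(k)\le0$, take any member of $\cM$ containing $k$ and $z$. The left side of \eqref{tilt} then vanishes.

Suppose that $G:=G_z(k)>0$. Translate coordinates so that $k=0$. This does not affect Lemma \ref{l:full} or Proposition \ref{p:ext}, and the constants below depend only on $R$ and the data. Write $z=(q,\eta)$, so that $G=-q\cdot\eta$. The set
\[
N=\{y\in H\,|\,Q(y)=Q(y-z)=0\}
\]
is bounded by \eqref{bdd}. Let $S$ be maximal among its monotone subsets. Then $S\cup\{0\}$ is monotone. Let $M(k,z)\in\cM$ contain it.

We claim that
\begin{equation}\label{claim}
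\begin{array}{c}
\mbox{for each $e\in\R^n$, $S$ contains a point}\\
y=(q+se,\eta')\quad\mbox{with}\quad e\cdot\eta'=e\cdot\eta.
\end{array}
\end{equation}
The set $F=H_S$ is full and contains $0$ and $z$. Hence $F_{\{0\}}$ is full. By Lemma \ref{l:full}(a), it contains a point $y_1$ of the form in \eqref{claim}; if $e=0$, any point over $q$ will do. The segment $[z,y_1]$ is null, so it lies in $F$, and all its points have the same form. Since $Q(z)<0\le Q(y_1)$, it contains a point $y$ with $Q(y)=0$. Then $y\in N\cap H_S$, and maximality gives $y\in S$. This proves \eqref{claim}.

Let $w=(p,\beta)\in M(k,z)$, so that $Q(w)\ge0$. We may assume $G_z(w)>0$, and then $|w|\le C$ by \eqref{bdd}. We have
\begin{equation}\label{expand}
G_z(w)=G+q\cdot\beta+p\cdot\eta-Q(w).
\end{equation}

Apply \eqref{claim} with $e=0$. The inequality $Q(y-w)\ge0$ reads $q\cdot\beta-Q(w)\le-p\cdot\eta'$. Hence
\[
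G_z(w)\le G+C|p|.
\]
If $|p|^2\le Q(w)$, this implies \eqref{tilt} for any $c_0\le1$.

Now let $|p|^2>Q(w)$. Put $\tau=c_0|p|$ and apply \eqref{claim} with $e=p-\tau q$. For small $c_0$ we have $|e|\ge|p|/2$. Since $y$ is bounded, $|s|\le C_1/|p|$ with $C_1$ independent of $c_0$. Decreasing $c_0$, we get $\mu:=1-s\tau\ge1/2$. From $Q(y)=0$ we have $q\cdot\eta'=-s\,e\cdot\eta$, and therefore
\[
p\cdot\eta'=e\cdot\eta+\tau q\cdot\eta'=\mu\,e\cdot\eta=\mu(p\cdot\eta+\tau G).
\]
Also $q+se=\mu q+sp$. Thus
\[
0\le Q(y-w)=(1-s)Q(w)-\mu(q\cdot\beta+p\cdot\eta+\tau G).
\]
Together with \eqref{expand}, this gives
\[
G_z(w)\le(1-\tau)G+2|1-s|Q(w)\le\exp(-\tau)\,G+C\frac{Q(w)}{|p|}.
\]
The last quotient is at most $\sqrt{Q(w)}$, and \eqref{tilt} follows.
\end{proof}

\section{Proof of the key lemma}\label{s:key}

Let $u$, $R_0$, $E$ and $\xi$ be as in Lemma \ref{l:key}. Fix $0<\epsilon<1$, and put
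\begin{gather*}
\omega=\max\{|\sigma(p)-\sigma(q)|\;|\;|p|,|q|\le R_0+1,\ |p-q|\le2\epsilon\},\\
z=\kappa(Du+\epsilon\xi).
\end{gather*}

\subsection*{Step 1: Choice of the flux}
The functional
\[
J(V)=\int_EG_z(Du,V)_+=\epsilon\int_E\Big(\xi\cdot\big(V-\sigma(Du+\epsilon\xi)\big)\Big)_+
\]
is convex and continuous on $L^{m'}$. By Lemma \ref{l:closed}, it has a minimizer $V$ on $\cV(u)$. Put $w=(Du,V)$ and
\[
\Delta=\int_E\big(G_z(w)-2\epsilon\omega\big)_+.
\]
We shall prove that $\Delta=0$. This gives $\xi\cdot(V-\sigma(Du))\le3\omega$ a.e.\ in $E$. The lemma then follows, because $\omega\to0$ as $\epsilon\to0$.

\subsection*{Step 2: Oscillation}
Approximate the triple $(w,\xi,\mathbf 1_E)$ by simple functions with values in its range, and approximate their level sets by unions of grid cubes. For each $j$ we obtain finitely many disjoint open cells, filling $\Omega_T$ up to a null set, and a triple $(w_j,\xi_j,\mathbf 1_{E_j})$ that is constant on each cell, with
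\[
w_j=(p_j,\beta_j)\in H,\qquad|\xi_j|\le1,\qquad|p_j|\le R_0\ \mbox{ on }E_j.
\]
These triples converge a.e.\ to $(w,\xi,\mathbf 1_E)$, and $w_j\to w$ in $\LL$. Put $z_j=\kappa(p_j+\epsilon\xi_j)$ and $G_j=G_{z_j}$.

Call a cell \emph{active} if it lies in $E_j$ and $G_j(w_j)>2\epsilon\omega$ there. On each active cell, apply Lemma \ref{l:osc} to $w_j$ and $z_j$. On the other cells, take the zero test pair and $k=w_j$. With small enough tolerances, we obtain a test pair $(\varphi_j,\Psi_j)$ in $\Omega_T$ and a simple function $k_j\colon\Omega_T\to H$ such that
\begin{equation}\label{approx}
\|\varphi_j\|_\infty+\|w+(D\varphi_j,\Psi_j)-k_j\|_{\LL}\to0,
\end{equation}
and such that the errors in \eqref{osc2} sum to at most $1/j$.

By \eqref{growth} and \eqref{bdd}, the functions $w_j$, $z_j$ and $k_j$ are bounded on $E_j$ by a number $R$ independent of $j$. In particular, $(k_j)$ is bounded in $\LL$. Let $c_0$ be the constant of Lemma \ref{l:tilt} for this $R$, and put $\theta=1-\exp(-c_0\epsilon)>0$.

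On an active cell, every $k\in S_{z_j}$ satisfies
\begin{equation}\label{gain}
\exp(-c_0|p_k-p_j|)\,G_j(k)\le(1-\theta)G_j(k)+2\theta\epsilon\omega.
\end{equation}
This is clear if $G_j(k)=0$ or $|p_k-p_j|\ge\epsilon$. In the remaining case $k\in K$ and $|p_k-p_j|<\epsilon$. Then $G_j(k)\le2\epsilon\omega$ by the definition of $\omega$, and \eqref{gain} follows again.

Integrate \eqref{gain} over the active cells, use \eqref{osc2}, and add the other cells of $E_j$. The result is
\[
\begin{split}
I_j&:=\int_{E_j}\exp(-c_0|p_{k_j}-p_j|)\,G_j(k_j)_+\\
&\le\int_{E_j}\Big(G_j(w_j)_+-\theta\big(G_j(w_j)-2\epsilon\omega\big)_+\Big)+\frac1j.
\end{split}
\]
By bounded convergence,
\begin{equation}\label{upper}
\limsup_{j\to\infty}I_j\le J(V)-\theta\Delta.
\end{equation}

\subsection*{Step 3: Correction}
Define a simple function $M_j\colon\Omega_T\to\cM$ as follows. On $E_j$, let $M_j=M(k_j,z_j)$. Elsewhere, choose for each value of $k_j$ a member of $\cM$ containing it. Proposition \ref{p:solve} gives a subsolution $(u_j,V_j)$ with
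\[
w_j':=(Du_j,V_j)\in M_j\quad\mbox{a.e.}
\]
Since $k_j\in M_j$, we have $Q(w_j'-k_j)\ge0$. By Lemma \ref{l:corr} and \eqref{approx},
\[
u_j\to u\ \mbox{ in }\cY,\qquad\int_{\Omega_T}Q(w_j'-k_j)\to0.
\]
As $u$ is stable, $Du_j\to Du$ in $L^m$, and hence $Du_j-p_j\to0$ in $L^m$. Integrating \eqref{tilt} over $E_j$ now gives
\begin{equation}\label{middle}
\int_{E_j}G_j(w_j')_+\le I_j+o(1).
\end{equation}

\subsection*{Step 4: Passage to the limit}
Along a subsequence, $V_j\rightharpoonup V'$, and $V'\in\cV(u)$ by Lemma \ref{l:closed}. We have
\[
\mathbf 1_{E_j}G_j(w_j')=\mathbf 1_{E_j}(p_j+\epsilon\xi_j-Du_j)\cdot\big(V_j-\sigma(p_j+\epsilon\xi_j)\big).
\]
The first factor tends to $\mathbf 1_E\,\epsilon\xi$ strongly in $L^m$. The second tends to $V'-\sigma(Du+\epsilon\xi)$ weakly in $L^{m'}$. So the product tends to $\mathbf 1_EG_z(Du,V')$ weakly in $L^1$. By the minimality of $V$, weak lower semicontinuity, \eqref{middle} and \eqref{upper},
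\[
J(V)\le J(V')\le\liminf_{j\to\infty}\int_{E_j}G_j(w_j')_+\le J(V)-\theta\Delta.
\]
Hence $\Delta=0$. This proves Lemma \ref{l:key}, and with it Theorems \ref{t:simple} and \ref{t:detail}. \qed

\section{Proofs of the one-dimensional theorems}\label{s:1d}

\subsection{Local perturbations for arbitrary coefficients}
In \cite{KY}, the condition $c=b_x+d(t)$ ensures that a perturbation with zero spatial mean changes the flux only locally. We obtain locality by solving a scalar control problem instead.

\begin{lem}\label{l:control}
Let $b,c$ be continuous on the closure of $O=(x_1,x_2)\times(t_1,t_2)$, and let $\chi\in C_c^\infty(O)$. There are $\varphi_j\in C_c^1(O)$ and $\Psi_j\in C_c(O)$ such that
\[
(\varphi_j)_t=(\Psi_j)_x+b(\varphi_j)_x+c\varphi_j,
\]
and such that $\varphi_j$, $(\varphi_j)_t$, $\Psi_j$ and $(\varphi_j)_x-\chi\cos jx$ tend to zero uniformly.
\end{lem}

\begin{proof}
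Write $\mathcal L\varphi=\varphi_t-b\varphi_x-c\varphi$. For $v\in C_c^\infty(x_1,x_2)$, put
\[
\ell_t(v)=\int_{x_1}^{x_2}\big(b(x,t)v'+c(x,t)v\big)\,dx.
\]
Let $\psi_j=-j^{-2}(\chi\cos jx)_x$. Then $\psi_j$, $(\psi_j)_t$ and $(\psi_j)_x-\chi\cos jx$ tend to zero uniformly. So does $\int_{x_1}^x\mathcal L\psi_j$, by the uniform continuity of $b\chi$. Since $\psi_j$ has zero spatial mean,
\[
e_j(t):=\int_{x_1}^{x_2}\mathcal L\psi_j\,dx=-\ell_t(\psi_j(\cdot,t)).
\]
If every $\ell_t$ vanishes on functions of zero mean, then $e_j=0$, and we take $\varphi_j=\psi_j$.

Otherwise, fix $v$ of zero mean with $\mu(t):=\ell_t(v)\not\equiv0$, and fix $\rho\in C_c^\infty(x_1,x_2)$ with $\int\rho=1$. Put $\nu(t)=\exp(-\int_{t_1}^t\ell_s(\rho)\,ds)$. Choose $\eta\in C_c^\infty(t_1,t_2)$ with $\int\nu\mu\eta=1$, and set
\[
\lambda_j=\int_{t_1}^{t_2}\nu e_j,\qquad a_j(t)=\frac1{\nu(t)}\int_{t_1}^t\nu\,(\lambda_j\mu\eta-e_j).
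\]
Then $\lambda_j\to0$, $a_j\in C_c^1(t_1,t_2)$, and $a_j\to0$ in $C^1$. The function $\varphi_j=\psi_j+a_j\rho+\lambda_j\eta v$ satisfies
\[
\int_{x_1}^{x_2}\mathcal L\varphi_j\,dx=e_j+a_j'-\ell_t(\rho)a_j-\lambda_j\mu\eta=0.
\]
In both cases, $\Psi_j=\int_{x_1}^x\mathcal L\varphi_j$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{t:lip}}
With Lemma \ref{l:control} available, we follow the scheme of \cite{KY}. Let $\cA_1$ consist of the pairs $(u,V)\in C^1(\bar\Omega_T)\times C(\bar\Omega_T)$ such that
\begin{itemize}
\item $(u,V)=(u^*,V^*)$ outside a compact subset of $E^*$;
\item $u_t=V_x+bu_x+cu+f$ in distributions, and $(u_x,V)\in U$ on $E^*$;
\item the sup norms of $u-u^*$, $u_t-u^*_t$ and $V-V^*$ are less than $\epsilon$.
\end{itemize}
This set contains $(u^*,V^*)$, and its first components are uniformly Lipschitz. Let $\cX_1$ be its uniform closure. As in Section \ref{s:proof}, the map $(u,V)\mapsto u_x\in L^2$ is continuous at each point of a dense $G_\delta$ set $\mathcal C\subset\cX_1$. On $\bar U$, put
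\[
d(s,r)=\min\{s-s_r^-,\,s_r^+-s\}.
\]

Let $(u,V)\in\cA_1$. Choose finitely many disjoint open rectangles compactly contained in $E^*$, and a smooth $\chi$ compactly supported in their union, such that
\[
0\le\chi\le\tfrac12d(u_x,V)\ \mbox{ on }E^*,\qquad\int\chi\ge\frac14\int_{E^*}d(u_x,V).
\]
Apply Lemma \ref{l:control} in each rectangle. For large $j$, the pair $(u+\varphi_j,V+\Psi_j)$ lies in $\cA_1$. It converges uniformly to $(u,V)$, and
\begin{equation}\label{1dgain}
\lim_{j\to\infty}\|(\varphi_j)_x\|_{L^1}=\frac2\pi\int\chi\ge\frac1{2\pi}\int_{E^*}d(u_x,V).
\end{equation}

Now let $(u,V)\in\mathcal C$, and let $(u^i,V^i)\in\cA_1$ converge to it. Perturb each $(u^i,V^i)$ as above, with $j$ so large that the perturbed pairs also converge to $(u,V)$. The spatial derivatives of both sequences converge to $u_x$ in $L^2$. By \eqref{1dgain}, $\int_{E^*}d(u^i_x,V^i)\to0$. Hence $u_x\in\{s_V^-,s_V^+\}$, and so $V=\sigma(u_x)$, a.e.\ in $E^*$.

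Outside $E^*$ we have $u=u^*$ and $V=V^*=\sigma(u_x)$ a.e. Also $u(\cdot,0)=u_0$. Since $s_{r_1}^->0$, the set $E^*$ stays away from the lateral boundary, so the Neumann condition holds. The linear equation passes to the limit. Thus $u$ is a Lipschitz forward solution satisfying (a)--(c).

The functional $\Gamma$ is continuous on $\cX_1$, because it is affine in $u_x$ with coefficients continuous in $V$. On $\mathcal C$ it equals the fraction of $E^*$ where $u_x>s_2$. So (d) holds at all points of $\mathcal C$ near $(u^*,V^*)$. Finally, $d>0$ on $U$, so \eqref{1dgain} shows that $\cX_1$ has no isolated points. Every neighborhood of $(u^*,V^*)$ therefore contains a continuum of points of $\mathcal C$. Their first components are distinct, since $V=\sigma(u_x)$. \qed

\subsection{Proof of Theorem \ref{t:rough}}
We join the two forward branches by a horizontal segment. Its height depends on $x$ so irregularly that no flux can follow it on a set of positive measure.

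Let $d_i(x)$ be the binary digits of $x\in(0,1)$, and put
\[
\varrho(x)=r_1+\frac{r_2-r_1}2\sum_{i\ge1}\Big(\frac23\Big)^id_i(x)\in[r_1,r_2].
\]
We claim that $B=\{v=\varrho\}$ is null for every $v\in H^1(0,1)$. Let $T_i$ flip the $i$th digit. It preserves measure and moves points by $2^{-i}$, so $|B\setminus T_iB|\to0$. Thus, for a.e.\ $x\in B$, we have $T_ix\in B$ for infinitely many $i$. The corresponding difference quotients of $v$ have modulus $\frac12(r_2-r_1)(4/3)^i$. Since $v$ is differentiable a.e., the claim follows.

Define $a(x,s)=\varrho(x)$ for $s^-_{\varrho(x)}\le s\le s^+_{\varrho(x)}$, and $a(x,s)=\sigma(s)$ otherwise. This function is continuous and nondecreasing in $s$, and it satisfies the inequalities in \eqref{flux} with $m=2$. The functional
\[
I(v)=\int_0^1\!\!\int_0^{v'(x)}a(x,s)\,ds\,dx
\]
with domain $H^1(0,1)$ is convex and lower semicontinuous on $L^2(0,1)$.

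By \cite[Theorem 3.6]{Br}, the gradient flow of such a functional, with initial datum in its domain and source $h\in L^2(\Omega_T)$, has a unique solution $u=S(h)$ with $u_t\in L^2(\Omega_T)$. Here this means that $V=a(x,u_x)\in L^2(0,T;H_0^1)$ and $u_t=V_x+h$. The energy identity gives
\begin{equation}\label{flow}
\|u(t)\|_{H^1}^2+\int_0^t\|u_t\|_{L^2}^2\le C\Big(1+\int_0^t\|h\|_{L^2}^2\Big).
\end{equation}
By the claim, $V\ne\varrho$ a.e. Therefore
\begin{equation}\label{avoid}
u_x\notin[s^-_{\varrho(x)},s^+_{\varrho(x)}]\supset[s_1,s_2]\quad\mbox{and}\quad V=\sigma(u_x)\qquad\mbox{a.e.}
\end{equation}

Next let $h_j\rightharpoonup h$ in $L^2(\Omega_T)$, and put $u_j=S(h_j)$ and $V_j=a(x,(u_j)_x)$. By \eqref{flow}, $(u_j)$ is precompact in $L^2(\Omega_T)$. Testing the difference of the equations with $u_j-u$ gives $u_j\to u$ in $L^2$ and
\[
0\le q_j:=(V_j-V)\big((u_j)_x-u_x\big)\to0\quad\mbox{in $L^1$}.
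\]
By \eqref{avoid}, $a(x,\cdot)$ is strictly increasing near $u_x(x,t)$ for a.e.\ $(x,t)$. Hence $(u_j)_x\to u_x$ in measure. Since $|(u_j)_x|^2\le C(q_j+1+|u_x|^2)$, the convergence holds in $L^2$.

Thus the map $\mathcal T(h)=\mathcal G(x,t,S(h),S(h)_x)$ is continuous and compact on $L^2(\Omega_T)$. By \eqref{flow},
\[
\int_0^t\|\mathcal Th\|_{L^2}^2\le C_2+C_2\int_0^t\!\!\int_0^s\|h\|_{L^2}^2.
\]
So $\mathcal T$ preserves the closed bounded convex set
\[
\Big\{h\;\Big|\;\int_0^t\|h\|_{L^2}^2\le2C_2\exp(2C_2t)\mbox{ for all }t\in[0,T]\Big\}.
\]
Schauder's theorem gives a fixed point $h$. By \eqref{avoid}, $u=S(h)$ is the required solution. \qed

\begin{thebibliography}{99}

\bibitem{Br} H. Brezis, ``Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert,'' North-Holland, Amsterdam, 1973.

\bibitem{BMM} M. Bul\'\i\v cek, J. M\'alek and E. Maringov\'a, {\em On nonlinear problems of parabolic type with implicit constitutive equations involving flux}, arXiv:2009.06917.

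\bibitem{CKK} H. J. Choi, S. Kim and Y. Koh, {\em Adhesion and volume filling in one-dimensional population dynamics under no-flux boundary condition}, arXiv:2409.05909.

\bibitem{DM} B. Dacorogna and P. Marcellini, ``Implicit partial differential equations,'' Birkh\"auser, Boston, 1999.

\bibitem{DF} H. Debrunner and P. Flor, {\em Ein Erweiterungssatz f\"ur monotone Mengen}, Arch. Math., {\bf 15} (1964), 445--447.

\bibitem{De} S. Demoulini, {\em Young measure solutions for a nonlinear parabolic equation of forward-backward type}, SIAM J. Math. Anal., {\bf 27} (1996), 376--403.

\bibitem{GKY} B. Guo, S. Kim and B. Yan, {\em Irregular diffusions and loss of regularity in polyconvex gradient flows}, arXiv:2601.01035.

\bibitem{Ho} K. H\"ollig, {\em Existence of infinitely many solutions for a forward backward heat equation}, Trans. Amer. Math. Soc., {\bf 278} (1983), 299--316.

\bibitem{KY15} S. Kim and B. Yan, {\em Convex integration and infinitely many weak solutions to the Perona-Malik equation in all dimensions}, SIAM J. Math. Anal., {\bf 47} (2015), 2770--2794.

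\bibitem{KY18} S. Kim and B. Yan, {\em On Lipschitz solutions for some forward-backward parabolic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, {\bf 35} (2018), 65--100.

\bibitem{KY17} S. Kim and B. Yan, {\em On Lipschitz solutions for some forward-backward parabolic equations. II: The case against Fourier}, arXiv:1602.04571.

\bibitem{KY} S. Kim and B. Yan, {\em Two-phase forward solutions for one-dimensional forward-backward parabolic equations with linear convection and reaction}, arXiv:1606.08546.

\bibitem{KYn} S. Kim and B. Yan, {\em Non-parabolic diffusion problems in one space dimension}, arXiv:1612.05350.

\bibitem{KP} D. Kinderlehrer and P. Pedregal, {\em Weak convergence of integrands and the Young measure representation}, SIAM J. Math. Anal., {\bf 23} (1992), 1--19.

\bibitem{Ki} B. Kirchheim, {\em Rigidity and geometry of microstructures}, Habilitation thesis, University of Leipzig, 2003.

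\bibitem{Ln} G. M. Lieberman, ``Second order parabolic differential equations,'' World Scientific, River Edge, NJ, 1996.

\bibitem{Li} J.-L. Lions, ``Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires,'' Dunod, Paris, 1969.

\bibitem{Ro} T. Roub\'\i\v cek, ``Nonlinear partial differential equations with applications,'' 2nd ed., Birkh\"auser, Basel, 2013.

\bibitem{Sl} M. Slemrod, {\em Dynamics of measure valued solutions to a backward-forward heat equation}, J. Dynam. Differential Equations, {\bf 3} (1991), 1--28.

\bibitem{Ya} B. Yan, {\em Convex integration for diffusion equations, I: Nonuniqueness and instability}, arXiv:1804.07624.

\bibitem{Zh} K. Zhang, {\em Existence of infinitely many solutions for the one-dimensional Perona-Malik model}, Calc. Var. Partial Differential Equations, {\bf 26} (2006), 171--199.

\bibitem{Zh1} K. Zhang, {\em On existence of weak solutions for one-dimensional forward-backward diffusion equations}, J. Differential Equations, {\bf 220} (2006), 322--353.

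\end{thebibliography}
\end{document}
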